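\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[inner=25mm, outer=25mm, textheight=225mm]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\tree{\mathcal{T}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Even cubings and fibrations]{Even cubings and fibrations of $n$--manifolds\\ with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
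This paper constructs, in every dimension $n,$ a closed $n$--manifold that has both an even cubing of non-positive curvature and a word hyperbolic fundamental group. These manifolds are branched coverings of the $n$--torus, carry Riemannian metrics of non-positive sectional curvature, and have very short hierarchies. Those of odd dimension fibre over the circle, and from dimension five onwards the fundamental group of the fibre is not hyperbolic. The construction starts from a circle and uses no arithmetic groups.
\end{abstract}

\maketitle


\section{Introduction}

Rubinstein and Tillmann~\cite{RT}, extending work of Aitchison, Matsumoto and Rubinstein~\cite{AMR} on cubed manifolds, study triangulations whose faces of codimension two all have even degree. In \cite[\S5]{RT} they build aspherical $n$--manifolds with very short hierarchies by gluing cells dual to even triangulations of $S^{n-1}.$ One would like to know whether such combinatorial constructions reach manifolds with \emph{word hyperbolic} fundamental group, as they do in dimension three.

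The usual criterion for hyperbolicity asks that the vertex links of a cubing be flag and have no empty squares. Januszkiewicz and \'Swi\c{a}tkowski~\cite{JS}, following an argument of Vinberg, show that no manifold of dimension $n\ge5$ meets this criterion. Hyperbolic groups of large dimension are built combinatorially in \cite{JS, Os1}, but they are not manifold groups. The known closed aspherical manifolds of large dimension with hyperbolic fundamental group, such as those of Gromov and Thurston~\cite{GT} or Charney and Davis~\cite{CD}, are made from pieces of arithmetic manifolds. Many of their groups act on CAT(0) cube complexes (see \cite{LR}), but this does not give a cubing of the manifold.

A related question is whether a closed aspherical manifold of dimension greater than three with hyperbolic fundamental group can fibre over the circle. Gromov~\cite[\S4.4]{Gr} proposed branched coverings of flat tori as a source of examples. Bestvina observed that the proposed coverings of the 5--torus do not have hyperbolic fundamental group, and Brady~\cite{Br} made the method work for products of three graphs; see \cite{Br, Kr} for this history. Italiano, Martelli and Migliorini~\cite{IMM} found cusped hyperbolic 5--manifolds that fibre. By filling the cusps they obtained a fibred pseudo-manifold with hyperbolic fundamental group, and hence the first non-hyperbolic subgroup of finite type in a hyperbolic group. Llosa Isenrich and Py~\cite{LP} used complex hyperbolic lattices to produce kernels with intermediate finiteness properties. In the other direction, Avramidi, Okun and Schreve~\cite{AOS} gave closed aspherical manifolds of odd dimension with hyperbolic fundamental group that do not virtually fibre.

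This paper answers both questions in all dimensions. We show in Theorem~\ref{thm:main} that for each $n\ge2$ there is a closed, orientable, smooth $n$--manifold $M$ such that
$$
\pi_1(M) \text{ is hyperbolic, and $M$ has }
\left\{\begin{array}{l}
\text{an even cubing of non-positive curvature,}\\
\text{a Riemannian metric of non-positive curvature,}\\
\text{a fibration over the circle, provided $n$ is odd.}
\end{array}\right.
$$
As far as we are aware, no closed aspherical manifold with hyperbolic fundamental group was known to have either the first or the third property in any dimension $n\ge5.$ The fibres give, in every even dimension from four onwards, a closed aspherical manifold whose fundamental group embeds in a hyperbolic group without being hyperbolic (Corollary~\ref{cor:fibres}).

Section~\ref{sec:cubings} introduces a class of branched coverings of the $n$--torus for which the three displayed properties are automatic. The coverings may be irregular, and the components of the branch set may cross. It then remains to find a member of this class with hyperbolic fundamental group.

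In Section~\ref{sec:books}, we pass from dimension $n$ to dimension $n+1$ by gluing books of $I$--bundles along a 4--valent graph, and we reduce hyperbolicity to a condition on a labelling of this graph. The condition is shown to be satisfiable in Section~\ref{sec:existence}. The reason is a counting argument: in a suitable finite covering, a geodesic crosses many more hyperplanes than it runs parallel to. We return to very short hierarchies in Section~\ref{sec:hierarchies}.

The proof uses Agol's theorem on cubulated hyperbolic groups~\cite{Ag}, the combination theorem of Bestvina and Feighn~\cite{BF1}, and the Lov\'asz local lemma. Raising the dimension inductively after passing to a large finite covering is a strategy found in \cite{JS, Os1}. The local lemma was used by Osajda~\cite{Os2} to label graphs of large girth for a different group-theoretic purpose. We do not obtain metrics of strictly negative curvature; see Problem~\ref{prob:negative}.


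\section{Even cubings and branched coverings of tori}
\label{sec:cubings}

The construction is described informally in \S\ref{subsec:examples}. The class of manifolds in which it takes place is defined in \S\ref{subsec:octagonal}, and its geometric properties are derived in \S\ref{subsec:curvature}. Throughout, \emph{hyperbolic group} means word hyperbolic group. We refer to \cite{BH} for standard facts on CAT(0) spaces and hyperbolic groups, and to \cite{HW} for hyperplanes in cube complexes.

\subsection{Examples}
\label{subsec:examples}

Suppose the hypersurface $H$ divides the closed manifold $X$ into two parts, $X^+$ and $X^-,$ which need not be connected. Slit two copies of $X\times[-\frac12,\frac12]$ along $X^-\times\{0\}$ and reglue them crosswise. The result is a double covering of $X\times[-\frac12,\frac12]$ branched along $H\times\{0\}.$ We call it a \emph{book}, after the books of $I$--bundles of 3--manifold topology~\cite{CS}.

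The boundary of a book consists of four copies of $X,$ called its \emph{ends}. Number the bottom and top of the first copy $0$ and $1,$ and those of the second copy $2$ and $3.$ The fibre of the projection from the book to $X$ is
\begin{equation}\label{eq:fibres}
\left\{\begin{array}{ll}
\text{two arcs, pairing the ends as } 01\,|\,23, & \text{over } X^+,\\
\text{two arcs, pairing the ends as } 12\,|\,30, & \text{over } X^-,\\
\text{a cross, joining all four ends,} & \text{over } H.
\end{array}\right.
\end{equation}
Books belonging to different hypersurfaces of $X$ can be glued along their ends by the identity of $X.$

\begin{example}[Surfaces]
If $X$ is a circle and $H$ is a pair of points, the book is a sphere with four holes. Every closed surface assembled from such books has negative Euler characteristic.
\end{example}

\begin{example}[An essential torus]\label{exa:torus}
Suppose $X$ is a 3--manifold, and the surfaces $H$ and $H'$ meet in a closed geodesic $\gamma.$ Glue both top ends of the book of $H$ to the bottom ends of the book of $H'.$ Over each point of $\gamma$ lie two crosses joined along two of their arms, and their union contains a circle. The product of this circle with $\gamma$ is an essential torus. No choice of further books removes it.
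\end{example}

\begin{example}[Avoiding the torus]
Now glue the two books of Example~\ref{exa:torus} along only one pair of ends. The two crosses then form a tree with six free arms, and we try to push $\gamma$ along each arm through the next book. If the hypersurface of that book is disjoint from $\gamma,$ the fibres offer one way through. If it contains $\gamma,$ they offer three. If it is crossed by $\gamma,$ there is none. When the books are chosen at random, the annuli swept out by $\gamma$ should therefore die out, provided the last case is more than twice as likely as the second.
\end{example}

\subsection{Octagonal manifolds and even cubings}
\label{subsec:octagonal}

Write $T^n=\R^n/\Z^n$ and identify $\C$ with $\R^2.$

\begin{definition*}
An \emph{octagonal $n$--manifold} is a closed, connected $n$--manifold $X$ together with a map $x=(x_1,\ldots,x_n)\colon X\to T^n$ having the following property. Each point of $X$ is the origin of a chart with coordinates $(z_1,\ldots,z_k,y)\in\C^k\times\R^{n-2k},$ in which, up to a permutation of the coordinates of $T^n,$
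\begin{equation}\label{eq:model}
x=(z_1^2,\ldots,z_k^2,\;y+c) \pmod{\Z^n}.
\end{equation}
The integer $k\ge0,$ the constant $c\in\R^{n-2k}$ and the permutation may depend on the point.
\end{definition*}

The circle $T^1$ is octagonal, and so is every connected finite covering of an octagonal manifold.

Near a point where $z_j\neq0,$ the coordinate $z_j$ may be replaced by two of the functions $x_a.$ Near a point where $z_j=0,$ the corresponding pair $\{a,b\}$ of indices is determined by the branching of $x,$ and $z_j$ is a continuous square root of $x_a+\mathrm{i}x_b$ or $x_b+\mathrm{i}x_a.$ It is therefore unique up to a linear isometry of $\C.$ It follows that the charts \eqref{eq:model} form a smooth atlas. Since $x$ is a local diffeomorphism away from a set of codimension two, $X$ is orientable.

A cubing of an $n$--manifold is \emph{even} if each $(n-2)$--cube has even degree. It has \emph{non-positive curvature} if each vertex link is a flag simplicial complex. In this case the universal covering, made of unit Euclidean cubes, is CAT(0).

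\begin{lemma}[Canonical cubing]\label{lem:cubing}
The components of $x^{-1}\big((0,1)^n\big)$ are the open $n$--cubes of a cubing of the octagonal manifold $X.$ Each vertex link is a join of $k$ cycles of length eight and $n-2k$ copies of $S^0,$ for some $k.$ In particular, the cubing has non-positive curvature and each $(n-2)$--cube has degree four or eight. Its hyperplanes are the components of the hypersurfaces $x_a^{-1}(\frac12).$
\end{lemma}

\begin{proof}
Over the open cube, $x$ is a proper local homeomorphism, and hence a trivial covering. The preimage of the real and imaginary axes under $z\mapsto z^2$ divides $\C$ into eight closed sectors, each of which maps homeomorphically to a closed quadrant. So \eqref{eq:model} shows that each inverse branch of $x$ extends to the closed cube, and that the resulting cubes meet face to face with the stated links. A join of flag complexes is flag. The remaining claims can be read off from the model.
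\end{proof}

Let $O=\{z\in\C : |\re z^2|\le\frac12,\ |\im z^2|\le\frac12\}.$ With the metric $4|z|^2|dz|^2$ pulled back by $z\mapsto z^2,$ this is a right-angled octagon having one cone point of angle $4\pi.$ Cutting $X$ along all hyperplanes leaves one \emph{dual cell} for each vertex. The chart at the vertex extends to identify this cell with
\begin{equation}\label{eq:cell}
O^k\times[-\tfrac12,\tfrac12]^{n-2k}.
\end{equation}

\subsection{Curvature and fibrations}
\label{subsec:curvature}

\begin{proposition}[octagonal implies non-positively curved]\label{pro:metric}
Every octagonal manifold has a smooth Riemannian metric of non-positive sectional curvature, in which the hyperplanes are totally geodesic and meet orthogonally.
\end{proposition}

\begin{proof}
Choose a smooth convex function $\psi\colon\R\to\R$ which is constant near $-\infty$ and satisfies $\psi(u)=2u+\log4$ for $u\ge-\log2.$ Put $\mu(z)=\exp\psi(\log|z|).$ Then $\mu$ extends to a smooth positive function on $\C,$ and $\log\mu$ is subharmonic. So $\mu|dz|^2$ is a smooth metric of non-positive curvature on $O.$ It agrees with the cone metric where $|z^2|\ge\frac14,$ and it is invariant under linear isometries of $\C.$

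Give each dual cell \eqref{eq:cell} the product metric, using $\mu|dz|^2$ on each octagon. This metric is
$$
dx_1^2+\cdots+dx_n^2+\sum_{j=1}^k\big(\mu(z_j)-4|z_j|^2\big)|dz_j|^2.
$$
The support of the $j$--th summand misses the facets coming from the boundary of the $j$--th octagon. Across any other facet, $z_j$ continues, up to a linear isometry, as one of the complex coordinates of the adjacent cell. Hence the metrics on the cells fit together to a smooth metric on $X,$ which is locally a product of non-positively curved surfaces and a Euclidean space. Near a point of $x_a^{-1}(\frac12),$ the function $x_a$ is one of the Cartesian coordinates of the Euclidean factor. This proves all claims.
\end{proof}

The next observation is the reason for looking at branched coverings of tori; compare \cite{Gr, Br}.

\begin{proposition}[odd dimension implies fibration]\label{pro:fibration}
Let $X$ be an octagonal $n$--manifold and $f=x_1+\cdots+x_n\colon X\to\R/\Z.$ If $n$ is odd, then $f$ is a smooth fibre bundle. If $n$ is even, then all critical points of $f$ are non-degenerate and have index $\frac n2.$
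\end{proposition}

\begin{proof}
In the chart \eqref{eq:model}, up to an additive constant,
$$
f=\sum_{j=1}^k\re\big((1-\mathrm{i})z_j^2\big)+y_1+\cdots+y_{n-2k}.
$$
If $2k<n,$ the origin is a regular point. If $2k=n,$ it is a non-degenerate critical point of index $k.$ So for odd $n$ the map $f$ is a submersion of a closed manifold, and hence a fibre bundle.
\end{proof}


\section{Books of $I$--bundles}
\label{sec:books}

Throughout this section, $X_0$ is an octagonal $n$--manifold, $n\ge1,$ with hyperbolic fundamental group, and $\widetilde X$ is its universal covering with the CAT(0) cubical metric. We choose hypersurfaces in a finite covering of $X_0$ in \S\ref{subsec:labels}, determine the annuli in the associated books in \S\ref{subsec:annuli}, and glue the books in \S\ref{subsec:conditions}. The following two results are used.

\begin{theorem}[Agol~\cite{Ag}, Haglund--Wise~\cite{HW}]\label{thm:separable}
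If the fundamental group of a compact cube complex of non-positive curvature is hyperbolic, then each of its quasiconvex subgroups is an intersection of subgroups of finite index.
\end{theorem}

An action on a tree is \emph{acylindrical} if there is a uniform bound on the diameters of the fixed sets of the non-trivial elements.

\begin{theorem}[Bestvina--Feighn~\cite{BF1}; see \cite{Ka} for this form]\label{thm:combination}
Suppose a finite graph of groups has hyperbolic vertex groups, and its edge groups are finitely generated and quasi-isometrically embedded in the adjacent vertex groups. If the action on the Bass--Serre tree is acylindrical, then the fundamental group of the graph of groups is hyperbolic.
\end{theorem}

\subsection{Labels and types}
\label{subsec:labels}

A family $h$ of pairwise disjoint hyperplanes in $\widetilde X$ has a dual tree $\tree_h.$ We give this tree one vertex for each hyperplane in $h$ and one for each \emph{region}, that is, each component of the complement of their union. Each hyperplane is joined to the two regions next to it.

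\begin{lemma}[Crossing is more frequent than parallelism]\label{lem:labels}
There is a connected finite covering $X\to X_0$ and a partition of the hyperplanes of $\widetilde X$ into a finite set $L$ of non-empty $\pi_1(X)$--invariant families, with the following properties.
\begin{enumerate}
\item The hyperplanes in each $h\in L$ are pairwise disjoint. The regions of $h$ have $\pi_1(X)$--invariant signs, such that adjacent regions have opposite signs.
\item A non-trivial element of $\pi_1(X)$ preserves at most one hyperplane in each $h\in L.$
\item For each non-trivial $\gamma\in\pi_1(X),$
$$
\#\{h\in L : \gamma \text{ fixes no vertex of } \tree_h\}\;>\;2\cdot\#\{h\in L : \gamma\text{ preserves a hyperplane in } h\}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma=\pi_1(X_0).$ Since $\Gamma$ is hyperbolic, there is $\delta>0$ such that any two parallel geodesic lines in $\widetilde X$ are at distance at most $\delta.$ By cocompactness there is an upper bound $q$ for the number of hyperplanes meeting a closed ball of radius $\delta.$ Put
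$$
R=2q+1+4n\qquad\text{and}\qquad D=\max\{R,2\delta\}.
$$

Let $H$ be a hyperplane of $\widetilde X,$ with stabiliser $K\le\Gamma.$ Since $H$ is convex and $K$ acts on it cocompactly, $K$ is quasiconvex. Moreover, the elements $g\in\Gamma\setminus K$ with $d(H,gH)\le D$ form finitely many double cosets $Kg_jK.$ By Theorem~\ref{thm:separable} there is a normal subgroup $\Gamma_1$ of finite index in $\Gamma$ such that no $g_j$ lies in $K\Gamma_1.$ Then $\Gamma_1$ misses all the double cosets $Kg_jK.$ Taking an intersection, we may use the same $\Gamma_1$ for one representative $H$ of each of the finitely many $\Gamma$--orbits of hyperplanes. Let $L$ be the set of $\Gamma_1$--orbits of hyperplanes. As $\Gamma_1$ is normal, we have:
\begin{equation}\label{eq:far}
\text{distinct hyperplanes in the same family $h\in L$ are at distance greater than $D.$}
\end{equation}
For each $h\in L,$ give the regions of $h$ alternating signs. Each element of $\Gamma_1$ either preserves all of these signs or reverses all of them. Let $X$ be the covering corresponding to the finite index subgroup of $\Gamma_1$ that preserves the signs for every $h.$ This gives (1).

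Let $\gamma\in\pi_1(X)$ be non-trivial, and choose a point $u$ on an axis $\ell$ of $\gamma.$ A hyperplane preserved by $\gamma$ is closed and convex, and so contains an axis of $\gamma.$ This axis is parallel to $\ell.$ Hence every such hyperplane meets the ball of radius $\delta$ about $u.$ Together with \eqref{eq:far} this gives (2), and it shows that the right hand side in (3) is at most $2q.$

Let $u'\in\ell$ be at distance $R$ from $u.$ Choose $n$--cubes containing $u$ and $u',$ and a vertex of each. These vertices are at distance at least $R-2\sqrt n.$ The number of hyperplanes separating them equals their distance in the 1--skeleton, and so is at least $R-2\sqrt n.$ At most $2n$ hyperplanes meet the two cubes. Hence at least $2q+1$ hyperplanes have $u$ and $u'$ strictly on opposite sides. All of them meet a segment of length $R,$ so by \eqref{eq:far} they belong to distinct families.

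Let $H\in h$ be one of these hyperplanes. By convexity, $\ell\cap H$ is compact and connected, and the two ends of $\ell$ lie on opposite sides of $H.$ The hyperplanes $\gamma^jH\in h$ are therefore pairwise distinct, and the number of them separating $u$ from $\gamma^su$ tends to infinity with $s.$ So $\gamma$ has unbounded orbits in $\tree_h$ and fixes no vertex. The left hand side in (3) is thus at least $2q+1.$
\end{proof}

Fix $X$ and $L$ as in the lemma, and call the elements of $L$ \emph{labels}. Let $\gamma\in\pi_1(X)$ be non-trivial. Its fixed set in $\tree_h$ is a subtree. By (1) and (2) there are only three possibilities for it, which we record by a symbol:
$$
\tau_\gamma(h)=\left\{\begin{array}{ll}
\times & \text{if the fixed set is empty,}\\
\pm & \text{if it is a single region, and this has sign $\pm$,}\\
\parallel & \text{if it consists of one hyperplane and the two adjacent regions.}
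\end{array}\right.
$$
A \emph{type} is a function $\tau\colon L\to\{\times,+,-,\parallel\}$ satisfying
\begin{equation}\label{eq:type}
\#\tau^{-1}(\times)>2\cdot\#\tau^{-1}(\parallel).
\end{equation}
Part (3) of the lemma says that each $\tau_\gamma$ is a type.

Guided by \eqref{eq:fibres}, we specify which ordered pairs $(i,j)$ of \emph{distinct} elements of $\{0,1,2,3\}$ are \emph{allowed} by each symbol. The symbol $\times$ allows none, and $\parallel$ allows all. The symbol $+$ allows $(i,j)$ if $\{i,j\}$ is $\{0,1\}$ or $\{2,3\}.$ The symbol $-$ allows $(i,j)$ if $\{i,j\}$ is $\{1,2\}$ or $\{3,0\}.$

\subsection{Annuli in a book}
\label{subsec:annuli}

For $h\in L,$ let $H_h\subset X$ be the image of the hyperplanes in $h.$ This is an embedded closed hypersurface, and the signs divide its complement into two parts $X^\pm.$ Let $N_h$ be the associated book, as defined in \S\ref{subsec:examples}. It is connected since $H_h\neq\emptyset.$ Denote the branched covering by
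$$
(p,t)\colon N_h\to X\times[-\tfrac12,\tfrac12].
$$
The map $p$ restricts to the identity of $X$ on each end. In particular, the fundamental group of each end is a retract of $\pi_1(N_h).$

A \emph{page} of $N_h$ is a component of $p^{-1}(X\setminus H_h),$ and a \emph{binding} is a component of $p^{-1}(H_h).$ A page is the product of a component of $X\setminus H_h$ with an arc. A binding is the product of a component of $H_h$ with a cross, and around the centre of the cross its four arms alternate with four pages. We use the same words for the lifts to the universal covering $\widetilde N_h.$

Hyperplanes and regions are convex in $\widetilde X,$ so $p$ is $\pi_1$--injective on each page and each binding. The pages and bindings are thus the vertex spaces of a splitting of $N_h,$ whose edge groups are the fundamental groups of components of $H_h.$ Let $\tree$ be the Bass--Serre tree of this splitting. Choose a lift $\tilde p\colon\widetilde N_h\to\widetilde X,$ and write $\gamma\mapsto\bar\gamma$ for the corresponding homomorphism of deck groups. Then $\tilde p$ induces an equivariant map
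$$
\tree\to\tree_h,
$$
taking pages to regions and bindings to hyperplanes. It is bijective on the edges at each page, and each binding has valence four. The homomorphism $\gamma\mapsto\bar\gamma$ is injective on each vertex stabiliser.

\begin{lemma}[Books have hyperbolic fundamental group]\label{lem:book}
Suppose the non-trivial element $\gamma\in\pi_1(N_h)$ fixes a vertex of $\tree.$ Then either $\tau_{\bar\gamma}(h)=\pm$ and the fixed set of $\gamma$ is a single page, or $\tau_{\bar\gamma}(h)={\parallel}$ and the fixed set lies in the subtree formed by one binding and its four pages. Moreover, $\pi_1(N_h)$ is hyperbolic.
\end{lemma}

\begin{proof}
We have $\bar\gamma\neq1.$ The fixed set of $\gamma$ is connected and maps into the fixed set $\Phi$ of $\bar\gamma$ in $\tree_h.$ If $\Phi$ is a single region, each component of its preimage is a single page. Otherwise $\Phi$ consists of a hyperplane and the two adjacent regions. Since $\tree\to\tree_h$ is injective on the edges at each page, each component of the preimage of $\Phi$ then consists of one binding and its four pages. This proves the first claim, and shows that the action on $\tree$ is acylindrical.

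The vertex and edge groups are identified with stabilisers in $\pi_1(X)$ of closed regions and of hyperplanes. They act cocompactly on these convex sets. So they are quasiconvex in $\pi_1(X),$ hence hyperbolic, and the inclusions between them are quasi-isometric embeddings. Theorem~\ref{thm:combination} now applies.
\end{proof}

\begin{lemma}[Annuli follow the fibres]\label{lem:annuli}
Suppose the non-trivial element $\gamma\in\pi_1(N_h)$ preserves two distinct boundary components $W$ and $W'$ of $\widetilde N_h,$ which cover the ends $i$ and $j$ respectively. Then $\bar\gamma\neq1,$ $i\neq j,$ and the pair $(i,j)$ is allowed by $\tau_{\bar\gamma}(h).$
\end{lemma}

\begin{proof}
The restriction of $\tilde p$ to $W$ is a homeomorphism onto $\widetilde X,$ so $\bar\gamma\ne1.$ For the same reason, the pages and bindings meeting $W$ span a $\gamma$--invariant subtree $\tree_W\subset\tree,$ which maps isomorphically to $\tree_h.$ The same holds for $W'.$

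If $W$ meets a binding, it does so at the tip of exactly one arm, and $\tree_W$ contains the two pages on either side of that arm. These two pages determine the arm, and hence $W.$ So $\tree_W\cap\tree_{W'}$ contains no path of the form page--binding--page. In particular, it contains no line.

If $\tau_{\bar\gamma}(h)=\times,$ then $\gamma$ has no fixed point in $\tree.$ Its axis lies in every invariant subtree, and so in $\tree_W\cap\tree_{W'}.$ This is impossible.

In the remaining cases, each of $\tree_W$ and $\tree_{W'}$ contains a copy of the fixed set of $\bar\gamma,$ and both copies are fixed by $\gamma.$ Suppose $\tau_{\bar\gamma}(h)=\pm.$ By Lemma~\ref{lem:book} both copies are the same page, which lies over a region of sign $\pm.$ Then $W$ and $W'$ contain the two sides of this page, and \eqref{eq:fibres} shows that $(i,j)$ is allowed. Suppose $\tau_{\bar\gamma}(h)={\parallel}.$ By Lemma~\ref{lem:book} both copies contain the same binding. Then $W$ and $W'$ meet different arms of this binding, and so $i\neq j.$
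\end{proof}

\subsection{Conditions for hyperbolicity}
\label{subsec:conditions}

A \emph{gluing graph} is a finite, connected, 4--valent graph $G$ in which the half-edges at each vertex are numbered $0,1,2,3,$ in such a way that every edge consists of one even and one odd half-edge. A \emph{labelling} is a function $\lambda$ from the vertices of $G$ to $L.$

Take a copy of $N_{\lambda(v)}$ for each vertex $v,$ and match its ends with the half-edges at $v$ according to their numbers. For each edge of $G,$ glue the two corresponding ends by the identity of $X.$ The result is a closed, connected $(n+1)$--manifold $M=M(G,\lambda).$ Since tops are glued to bottoms, the maps on the books combine to maps $p\colon M\to X$ and $t\colon M\to\R/\Z.$

\begin{lemma}[Gluing preserves the class]\label{lem:octagonal}
The map $(2\,x\circ p,\;2t)\colon M\to T^{n+1}$ makes $M$ an octagonal manifold.
\end{lemma}

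\begin{proof}
Take a point of $M,$ and a chart \eqref{eq:model} of $X$ at its image under $p.$ Replacing $z_j$ by $\sqrt2z_j$ and $y$ by $2y$ gives a chart in which $2x$ has the form \eqref{eq:model}. If $(p,t)$ is unbranched at the given point, we add $2t,$ shifted by a constant, as a further real coordinate.

Otherwise the point lies in the interior of a single book $N_h,$ over $H_h\times\{0\}.$ Near its image, $H_h$ is given by an equation $x_a=\frac12.$ Since $\frac12\notin\Z,$ the function $x_a$ corresponds to one of the real coordinates of the chart, say $y_1,$ and after the rescaling $2x_a=y_1$ modulo $\Z.$ Locally, $M$ is the double covering branched along $\{y_1=t=0\}.$ So we may replace $y_1$ and $t$ by a complex coordinate $z_{k+1}$ with $z_{k+1}^2=y_1+2t\,\mathrm{i}.$ This is a chart of the required form.
\end{proof}

A \emph{route of length $r$} in $G$ is a sequence $(v_s,i_s,j_s),$ $1\le s\le r,$ where $v_s$ is a vertex, $i_s\neq j_s$ are half-edges at $v_s,$ and for $s<r$ the half-edge $j_s$ at $v_s$ forms an edge with the half-edge $i_{s+1}$ at $v_{s+1}.$ Given a labelling $\lambda,$ the route is \emph{open} for the type $\tau$ if $(i_s,j_s)$ is allowed by $\tau(\lambda(v_s))$ for every $s.$

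\begin{proposition}[no long open route implies hyperbolic]\label{pro:criterion}
Suppose that for some $r\ge1$ no route of length $r$ is open for any type. Then $\pi_1(M(G,\lambda))$ is hyperbolic.
\end{proposition}

\begin{proof}
The books split $\pi_1(M)$ as a graph of groups over $G.$ The vertex groups are hyperbolic by Lemma~\ref{lem:book}. The edge groups are copies of $\pi_1(X).$ They are retracts of the adjacent vertex groups, and so are quasi-isometrically embedded in them. By Theorem~\ref{thm:combination}, it is enough to show that no non-trivial $\gamma\in\pi_1(M)$ fixes a segment with $r+1$ edges in the Bass--Serre tree.

Suppose $\gamma$ does. Fix one lift $\tilde p\colon\widetilde M\to\widetilde X$ of $p,$ and let $\bar\gamma\in\pi_1(X)$ be the corresponding image of $\gamma.$ Each of the $r$ interior vertices of the segment is a copy in $\widetilde M$ of the universal covering of a book. The two adjacent edges of the segment are distinct boundary components of this copy, and both are preserved by $\gamma.$ Apply Lemma~\ref{lem:annuli} to each copy, using the restriction of $\tilde p,$ so that the element $\bar\gamma$ is the same each time. The lemma shows that $\bar\gamma\neq1,$ and that the segment projects to a route of length $r$ in $G$ which is open for the type $\tau_{\bar\gamma}.$ This contradicts the hypothesis.
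\end{proof}


\section{Closed $n$--manifolds with hyperbolic fundamental group}
\label{sec:existence}

We first find labelled graphs to which Proposition~\ref{pro:criterion} applies, and then carry out the induction on dimension.

\subsection{Existence of labellings}

We use the Lov\'asz local lemma in the following form. Consider finitely many events, each determined by some of the members of a family of independent random variables. Suppose that for each event $A,$ the probabilities of the events sharing a variable with $A,$ including $A$ itself, have sum at most $\frac14.$ Then with positive probability none of the events occurs. This is \cite[Lemma 5.1.1]{AS}, with the weight of each event taken to be twice its probability.

\begin{lemma}[All long routes can be closed]\label{lem:labelling}
For every non-empty finite set $L$ there are an integer $r\ge1,$ a gluing graph $G$ and a labelling of $G$ such that no route of length $r$ is open for any type.
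\end{lemma}

\begin{proof}
Let $m=\#L$ and $\theta=1-\frac1m.$ There are at most $4^m$ types. Choose $r$ so large that
\begin{equation}\label{eq:r}
4^{m+1}r^2\theta^r\le\tfrac14.
\end{equation}
The free group $\langle\alpha,\beta\rangle$ is residually finite, so it has a finite quotient in which no non-empty reduced word of length at most $r$ is trivial. Let $G$ be the Cayley graph of this quotient. Number the initial and terminal halves of each $\alpha$--edge $1$ and $0,$ and those of each $\beta$--edge $3$ and $2.$ Then $G$ is a gluing graph. A route spells a reduced word, so the $r$ vertices of a route of length $r$ are distinct.

Choose the labels of the vertices independently and uniformly from $L.$ For each route of length $r$ and each type, consider the event that the route is open for the type. It is determined by the labels of the $r$ vertices of the route.

Fix a type $\tau.$ For $i\neq j,$ let $w(i,j)$ be the proportion of labels $h$ such that $\tau(h)$ allows $(i,j).$ Then $w(i,j)=w(j,i).$ For given $i,$ the symbols $\times,$ $\pm$ and $\parallel$ allow zero, one and three values of $j$ respectively. So \eqref{eq:type} gives
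\begin{equation}\label{eq:rows}
\sum_{j\ne i}w(i,j)=\frac{m-\#\tau^{-1}(\times)+2\cdot\#\tau^{-1}(\parallel)}{m}\le\theta .
\end{equation}
Since its vertices are distinct, a route is open for $\tau$ with probability $\prod_{s=1}^r w(i_s,j_s).$

Fix a vertex $v$ and a position $s_0,$ and sum this probability over all routes with $v_{s_0}=v.$ Such a route is specified by choosing $i_{s_0},$ then $j_{s_0},j_{s_0+1},\ldots,j_r$ in turn, and then $i_{s_0-1},\ldots,i_1$ in turn. All other entries are determined by the edges of $G.$ There are four choices for $i_{s_0}.$ Summing over the other $r$ choices in reverse order, each contributes a factor of at most $\theta,$ by \eqref{eq:rows} and the symmetry of $w.$ So the sum is at most $4\theta^r.$

Summing over $s_0$ and $\tau,$ the events involving the label of $v$ have total probability at most $4^{m+1}r\theta^r.$ Each event involves $r$ labels. By \eqref{eq:r} the local lemma applies, and there is a labelling for which none of the events occurs.
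\end{proof}

\subsection{Existence of even cubings and fibrations}

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is an octagonal $n$--manifold $M$ with hyperbolic fundamental group. In particular, $M$ is closed, orientable, smooth and aspherical, and has the following properties.
\begin{enumerate}
\item $M$ has a cubing of non-positive curvature in which each $(n-2)$--cube has degree four or eight.
\item $M$ has a Riemannian metric of non-positive sectional curvature.
\item If $n$ is odd, then $M$ is a smooth fibre bundle over the circle.
\item If $n$ is even, then $M$ has a circle-valued Morse function all of whose critical points have index $\frac n2.$
\end{enumerate}
\end{theorem}

\begin{proof}
The circle is an octagonal 1--manifold, and its fundamental group $\Z$ is hyperbolic. Suppose $X_0$ is an octagonal $n$--manifold with hyperbolic fundamental group. Choose $X$ and $L$ by Lemma~\ref{lem:labels}, and then $G$ and $\lambda$ by Lemma~\ref{lem:labelling}. The $(n+1)$--manifold $M(G,\lambda)$ is octagonal by Lemma~\ref{lem:octagonal}, and its fundamental group is hyperbolic by Proposition~\ref{pro:criterion}. The first statement follows by induction. The listed properties are given by Lemma~\ref{lem:cubing} and Propositions~\ref{pro:metric} and~\ref{pro:fibration}.
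\end{proof}

The deduction of the next result from a fibration is standard; compare \cite{IMM}.

\begin{corollary}\label{cor:fibres}
For every even $d\ge4$ there is a closed, orientable, aspherical, smooth $d$--manifold $F$ with the following properties.
\begin{enumerate}
\item $\pi_1(F)$ is a subgroup of a hyperbolic group. In particular, it contains no $\Z\times\Z$ and no other Baumslag--Solitar group.
\item $F$ has a diffeomorphism, no non-zero power of which fixes a non-trivial conjugacy class in $\pi_1(F).$
\item $\pi_1(F)$ is not hyperbolic.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $M$ of dimension $d+1$ as in Theorem~\ref{thm:main}, and let $F$ be a component of a fibre. Then $M$ is the mapping torus of a diffeomorphism $\varphi$ of $F.$ Since $F\times\R$ covers $M,$ the manifold $F$ is orientable and aspherical, and (1) holds. If a non-zero power of $\varphi$ fixed a non-trivial conjugacy class, then the torsion-free group $\pi_1(M)$ would contain $\Z\times\Z.$ This gives (2), and shows that $\Out(\pi_1(F))$ is infinite.

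By work of Paulin~\cite{Pa} and Rips (see \cite{BF2}), a torsion-free hyperbolic group with infinite outer automorphism group splits non-trivially over a trivial or infinite cyclic subgroup $C.$ Suppose $\pi_1(F)$ splits in this way. The vertex groups have infinite index, so they are fundamental groups of non-compact aspherical $d$--manifolds, and their homology vanishes in degree $d.$ The Mayer--Vietoris sequence then embeds $H_d(F;\Z)\cong\Z$ in $H_{d-1}(C;\Z)=0.$ This contradiction proves (3).
\end{proof}

Taking $d=4$ shows that the hyperbolisation theorem for closed, aspherical, atoroidal 3--manifolds has no counterpart one dimension higher, even at the level of fundamental groups.

\begin{problem}\label{prob:negative}
The metrics of Proposition~\ref{pro:metric} on the manifolds of Theorem~\ref{thm:main} have flat open sets, although their universal coverings contain no flat planes. For $n\ge4,$ can these manifolds be chosen to admit a locally $\mathrm{CAT}(-1)$ metric, or a Riemannian metric of negative curvature?
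\end{problem}


\section{Very short hierarchies}
\label{sec:hierarchies}

A hierarchy of a Haken $n$--manifold~\cite{FR} is called \emph{very short} in \cite{RT} if it reaches a collection of cells after only $n$ rounds of cutting. An octagonal $n$--manifold comes with such a hierarchy: cut along
$$
x_1^{-1}(\tfrac12),\quad x_2^{-1}(\tfrac12),\quad\ldots,\quad x_n^{-1}(\tfrac12)
$$
in turn. These hypersurfaces are embedded and two-sided, and by Proposition~\ref{pro:metric} they are totally geodesic and mutually orthogonal. The pieces left at the end are the dual cells \eqref{eq:cell}. Give a facet the colour $a$ if it lies in $x_a^{-1}(\frac12).$ By Lemma~\ref{lem:cubing}, the boundary of each cell is then dual to an $n$--coloured flag triangulation of $S^{n-1},$ and all gluings preserve colours. This is an instance of the construction in \cite[\S5]{RT}, and so Theorem~\ref{thm:main} gives:

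\begin{corollary}
For every $n\ge2$ there is a closed Haken $n$--manifold with hyperbolic fundamental group and a very short hierarchy, all of whose Haken cells are products of octagons and intervals.
\end{corollary}

\begin{remark}
For $n\ge3,$ the right-angled reflection group of each of these cells contains $\Z\times\Z.$ For $n\ge5$ the same is true of every cell dual to a flag triangulation of $S^{n-1},$ by \cite{JS}. Hyperbolicity is therefore due to the pattern in which the cells are glued, and cannot be detected in any one of them.
\end{remark}

\begin{problem}
Does some closed manifold of constant curvature $-1$ and dimension at least five have a cubing of non-positive curvature?
\end{problem}


\end{document}
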